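\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lt}{\operatorname{lt}}

\begin{document}

\title{Classification of complex braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

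\begin{abstract}
We classify polynomial pure braids in $\C^3$, both up to isotopy and up to polynomial automorphisms. A complete system of invariants is formed by complex analogues of Vassiliev invariants with values in the Milnor groups $K_{2m}(\C)$.
\end{abstract}

\maketitle

\section{Introduction}

Problem 1998-10 of Arnold's list \cite{A} calls for a complex version of the theory of Vassiliev invariants. Vassiliev \cite{V} took for complex knots the polynomial embeddings $\C\to\C^k$, proved that the cohomology of their spaces stabilizes, and found the first stable groups. A different approach, through holomorphic linking numbers, is taken in \cite{KhR}.

Spaces of complex knots are connected, so their topology does not tell one knot from another. The classification problem comes back if the paths are complexified together with the curves, that is, if isotopies are required to be polynomial. We solve this problem for pure braids with any number of strands. In particular, we obtain the complex counterpart of the theorem of Kohno and Bar-Natan \cite{Ko2}, \cite{BN} that Vassiliev invariants separate braids. Knots themselves are not classified here, see \S\ref{problems}.
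\medskip

Let $F$ be an algebraically closed field of characteristic zero, for example $\C$, and let $n\geq 2$. Denote by $C_n$ the variety of ordered $n$-tuples of distinct points of the affine plane, with the base point $P=(P_1,\dots,P_n)$, $P_i=(i,0)$.

A {\em complex braid} is a polynomial map $\beta:F\to C_n$ with $\beta(0)=\beta(1)=P$. It is the same as $n$ disjoint curves $z\mapsto(x_i(z),y_i(z),z)$ in $F^3$ which cross the planes $z=0$ and $z=1$ at the prescribed points. Two braids are
\begin{itemize}
\item {\em isotopic} if they are joined by a chain of polynomial families of braids $\beta_s$, $s\in F$;
\item {\em equivalent} if one is carried to the other by a polynomial automorphism of $F^3$ fixing the two planes pointwise;
\item {\em ambient isotopic} if this automorphism can be joined to the identity by a polynomial family of such automorphisms.
\end{itemize}

Let $\ft_n=\bigoplus_{m\geq1}\ft_n^m$ be the Lie algebra of horizontal chord diagrams. It is generated over $\Q$ by elements $t_{ij}=t_{ji}$, $i\neq j$, of degree 1 with the relations $[t_{ij},t_{kl}]=0$ and $[t_{ij},t_{ik}+t_{jk}]=0$, where $i,j,k,l$ are distinct. The element $\theta=\sum_{i<j}t_{ij}$ is central. Let $K_*(F)$ be the Milnor ring of $F$, i.e. the tensor ring of the group $F^*$ modulo the relations $\{a,1-a\}=0$. The groups $K_m(F)$, $m\geq2$, are vector spaces over $\Q$, see \cite{BT}. Put
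$$\G_n=\bigoplus_{m\geq 1}\ft_n^m\otimes K_{2m}(F).$$
This Lie algebra is locally nilpotent, because a symbol with a repeated entry is zero. Hence the Campbell--Hausdorff formula makes it a group.

\begin{theorem}
\label{main}
There is a surjective map $Z=(Z_1,Z_2,\dots)$ from the set of complex braids with $n$ strands to $\G_n$ with the following properties.
\begin{enumerate}
\item $Z(\beta)=Z(\beta')$ if and only if $\beta$ and $\beta'$ are isotopic, and if and only if they are ambient isotopic.
\item $Z(\beta)-Z(\beta')\in\theta\otimes K_2(F)$ if and only if $\beta$ and $\beta'$ are equivalent.
\end{enumerate}
\end{theorem}

The map $Z$ is also multiplicative (Proposition \ref{props}), so $\G_n$ is the complex pure braid group.

The components of $Z$ are of finite type in the following sense. A {\em diagram} is a collection of polynomials $x_1(z),\dots,x_n(z)$ with $x_i(0)=x_i(1)=i$, such that all roots of $\prod_{i<j}(x_i-x_j)$ are simple. These roots are the {\em crossings}; let $\delta$ be their number. A braid lying over the diagram has a height difference $\lambda_c=y_i(c)-y_j(c)\in F^*$ at each crossing $c$ of strands $i<j$. The braids with given $\lambda=(\lambda_c)$ form an affine space, hence are isotopic. Thus the group $F^*$ replaces the choice between an overcrossing and an undercrossing.

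An isotopy invariant with values in an Abelian group has {\em order} $\leq m$ if, for every diagram, all $(m+1)$-st differences of the corresponding function on the group $(F^*)^\delta$ vanish.

\begin{theorem}
\label{ftype}
The invariant $Z_m$ has order $\leq m$. Hence invariants of finite order separate complex braids.
\end{theorem}

As in the real case, a braid can be undone if its ends are set free.

\begin{theorem}
\label{straight}
Any $n$ disjoint curves $z\mapsto(x_i(z),y_i(z),z)$, where $x_i,y_i$ are polynomials, are carried to $n$ parallel lines by a polynomial automorphism of $F^3$ preserving $z$. In particular, any finitely many skew lines can be made parallel by a polynomial automorphism.
\end{theorem}

Artin's description of braids as mapping classes also has an analogue. Consider the polynomial automorphisms of $F^2$ fixing $P_1,\dots,P_n$. Let $M_n$ be the quotient of this group by the elements joined to the identity by a polynomial path within the group, and $SM_n\subset M_n$ be the subgroup of classes with Jacobian 1.

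\begin{theorem}
\label{mcg}
$SM_n\simeq\G_n/(\theta\otimes K_2(F))$.
\end{theorem}

A symbol with algebraically independent entries is non-zero, as its logarithmic differential shows. On the other hand, $K_2(\bar\Q)=0$ by \cite{Ga}. So we have

\begin{corollary}
For $F=\C$ and $n\geq3$ the complex pure braid group is torsion-free, divisible and locally nilpotent, but not nilpotent, and no finite set of the invariants $Z_m$ is complete. Every complex braid with algebraic coefficients is trivial. \hfill $\Box$
\end{corollary}

The isotopy classification is known for $n=2$. It amounts to the equality $\pi_1^{\A^1}(SL_2)(F)=K_2(F)$, see \cite{Mo}, \cite{AHW}, \cite{VW}, and we use it below. The $\A^1$-fundamental group of a plane with several punctures is described in \cite{AM}, \S5.2, by a universal property. Motivic linking numbers and $K_2$-coverings of knot complements are studied in \cite{LR} and \cite{WW}. In topology, $\ft_n$ is the graded Lie algebra of the real pure braid group \cite{Ko1} and, after regrading, the rational homotopy Lie algebra of $C_n(\C)$, see \cite{CG}.

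Several tools come from earlier work. The induction on strands is Artin's combing \cite{Ar}. Lemma \ref{conj} is the usual lifting of automorphisms through an affine modification \cite{KZ}, and Lemma \ref{stein} is a version for automorphisms of the Steinberg relation of Hu and Kriz \cite{HK}. Frolov and Dorofeev \cite{FD} use a nilpotent filtration by symbols of height differences in their study of complements of complex knots, and rectify particular knots by affine modifications.

\subsection{Notation}
\label{nota}
For a ring $A$, $G(A)$ is the group of automorphisms of the affine plane over $A$, and $G_r(A)$ is the stabilizer of $P_1,\dots,P_r$. Elements of $G(F[z])$ are called {\em paths}. Thus $M_n=G_n(F)/G_n^0$, where $G_n^0$ consists of the values $\gamma(1)$ of paths $\gamma\in G_n(F[z])$ with $\gamma(0)=1$. All values of a path from $G_n(F[z])$ have the same class in $M_n$. Any $g\in G(A)$ is joined to its linear part by the family
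\begin{equation}
\label{alex}
g_s(q)=s\,g(0)+s^{-1}(g(sq)-g(0)),\qquad g_s\in G(A[s]).
\end{equation}

Locally nilpotent Lie algebras over $\Q$ are regarded also as groups. A {\em line} in such an algebra is a one-dimensional subspace over $\Q$. By the Malcev correspondence (see \cite{Kh}), group homomorphisms between these algebras are Lie homomorphisms. Also, a subgroup generated by lines is divisible, hence is a subalgebra.

\subsection{Work plan}
In \S\ref{refl} we lift strands to paths of automorphisms. This proves Theorem \ref{straight} and gives generators and two families of relations for the kernel of $SM_n\to SM_{n-1}$. In \S\ref{inv} we define $Z$ as the monodromy of a torsor on $C_n$, an analogue of the Knizhnik--Zamolodchikov connection, and prove Theorem \ref{ftype}. In \S\ref{inj} we deduce from the two families of relations that $Z$ is injective on the kernel. Theorems \ref{main} and \ref{mcg} are proved in \S\ref{final}.

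\section{Reflections and straightening}
\label{refl}

\subsection{The Steinberg relation}

Put $\rho(a)(x,y)=(x,ay)$. A {\em vertical shear} is a map $(x,y)\mapsto(x,y+f(x))$.

\begin{definition} \rm
A {\em reflection} is a homomorphism $R:F^*\to G_n(F)$ of the form $R(a)=g^{-1}\rho(a)g$, where $g\in G(F)$ takes all points $P_1,\dots,P_n$ to the axis $y=0$.
\end{definition}

If a vertical shear $v$ fixes the points $gP_i$, then $g^{-1}vg\in G_n^0$, since $f$ can be replaced by $zf$.

\begin{lemma}
\label{conj}
Let $\mathcal O$ be the local ring of $F[z]$ at a point $c$, and $u$ its uniformizer. If $\Psi\in G(\mathcal O)$ and $\Psi(c)=1$, then $\rho(u)^{-1}\Psi\rho(u)$ belongs to $G(\mathcal O)$, and its value at $c$ is a vertical shear.
\end{lemma}

\noindent
{\it Proof.} If $\Psi=(x+uf(x,y),\,y+ug(x,y))$, then the conjugate map is $(x+uf(x,uy),\,y+g(x,uy))$. The same applies to $\Psi^{-1}$. \hfill $\Box$

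\begin{lemma}
\label{stein}
For any reflections $R,R'$ and any $a\neq0,1$, the classes of $R(a)$ and $R'(1-a)$ commute in $M_n$.
\end{lemma}

\noindent
{\it Proof.} Consider
$$\gamma(z)=R(z)^{-1}R'(1-z)^{-1}R(z)R'(1-z).$$
Apply Lemma \ref{conj} to the first three factors at $z=0$, and to the last three at $z=1$. It follows that $\gamma\in G_n(F[z])$. If $R=g^{-1}\rho g$, then $\gamma(0)=g^{-1}vg$ for a vertical shear $v$. Thus $\gamma(0)$, and therefore $\gamma(a)$, lies in $G_n^0$. \hfill $\Box$

\subsection{Lifting of one strand}

Put
$$r=n-1,\qquad p(x)=(x-1)\cdots(x-r),\qquad V=F\setminus\{1,\dots,r\}.$$
The shears
$$v(\mu)(x,y)=(x,\,y+\mu p(x)),\qquad e(\mu)(x,y)=(x+\mu y,\,y)$$
fix $P_1,\dots,P_r$. For $w\in V$ define
\begin{equation}
\label{std}
\begin{gathered}
g_w=v(-1/p(w))\,e(w-n)\,v(1/p(n)),\\
R_w(a)=g_w^{-1}\rho(a)g_w,\qquad k_w(a)=R_w(a)\rho(a)^{-1}.
\end{gathered}
\end{equation}
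Since $g_wP_n=(w,0)$, each $R_w$ is a reflection. Also $g_n=1$ and $R_n=\rho$.

\begin{lemma}
\label{lift}
Let $\xi,\eta,\mu,h\in F[z]$ satisfy $h\eta=1+\mu p(\xi)$, where $h=h_0\prod_j(z-c_j)^{d_j}\neq0$ and the roots $c_j$ are distinct. Put
$$\Phi=v(\mu)\,e(\xi-n)\,v(1/p(n)).$$
Then there is $W\in G_n(F[z,1/h])$ such that
$$\Phi'=\rho(h)^{-1}\Phi W\in G_r(F[z]),\qquad \Phi'P_n=(\xi,\eta).$$
If $h(b)\neq0$, then in $M_n$ we have
\begin{equation}
\label{word}
W(b)=\prod_jS_j(b-c_j)^{d_j},
\end{equation}
where the factors stand in the order of increasing indices, and the $S_j$ are defined recursively by
\begin{equation}
\label{rec}
S_j=A_j^{-1}R_{\xi(c_j)}A_j,\qquad A_j=\prod_{l<j}S_l(c_j-c_l)^{d_l}.
\end{equation}
\end{lemma}

\noindent
{\it Proof.} We have $\Phi P_n=(\xi,h\eta)$. At $z=c_j$ we have $\mu p(\xi)=-1$, so $\xi(c_j)\in V$ and $\Phi(c_j)=g_{\xi(c_j)}$.

We remove the linear factors of $h$ one at a time. Suppose that $\Psi\in G_r(F[z])$, $\Psi P_n=(\xi,\eta_1)$ and $\eta_1(c)=0$. Put $g=\Psi(c)$. Then $S=g^{-1}\rho g$ is a reflection. By Lemma \ref{conj},
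$$\Psi'=\rho(z-c)^{-1}\,\Psi\,S(z-c)=\bigl(\rho(z-c)^{-1}\,\Psi g^{-1}\rho(z-c)\bigr)\,g$$
belongs to $G_r(F[z])$, and $\Psi'(c)=vg$ for a vertical shear $v$. Clearly $\Psi'P_n=(\xi,\eta_1/(z-c))$.

If $c$ is a multiple root of $\eta_1$, then $v$ fixes all points $gP_i$. The reflection used in the next step at $c$ is then conjugate to $S$ by $g^{-1}vg\in G_n^0$, and so has the same image in $M_n$.

Starting from $\Phi$, make $d_1$ steps at $c_1$, then $d_2$ steps at $c_2$, and so on. Before the steps at $c_j$ the path has the form $\Psi=\rho(h_j)^{-1}\Phi W_j$, where $h_j=\prod_{l<j}(z-c_l)^{d_l}$ and $W_j$ is the product of the factors $S(z-c)$ used so far. Hence the next reflection is $W_j(c_j)^{-1}R_{\xi(c_j)}W_j(c_j)$. By induction the class of $W_j(c_j)$ is $A_j$. At the end we multiply on the left by $\rho(h_0)^{-1}$. \hfill $\Box$
\medskip

\noindent
{\it Proof of Theorem \ref{straight}.} A translation depending on $z$ makes the first strand constant and equal to $P_1$. Suppose that the first $r$ strands are $P_1,\dots,P_r$, and let $(\xi,\eta)$ be the next one. Then $p(\xi)$ and $\eta$ have no common roots, so the equation $h\eta=1+\mu p(\xi)$ has a solution with $h\neq0$. The inverse of the path $\Phi'$ from Lemma \ref{lift} straightens this strand and fixes the previous ones. For skew lines, choose a linear coordinate $z$ which is non-constant on each of them. \hfill $\Box$

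\subsection{Generators and a reciprocity law}

Let $M\subset M_n$ be the subgroup generated by all $R_w(a)$, and $N$ be the kernel of the natural map $SM_n\to SM_{n-1}$.

\begin{lemma}
\label{gen}
The group $N$ is generated by the elements $k_w(a)$, $w\in V$, $a\in F^*$. In particular, $N\subset M$.
\end{lemma}

\noindent
{\it Proof.} The element $k_w(a)=g_w^{-1}\cdot\rho(a)g_w\rho(a)^{-1}$ is a product of six shears $v(\cdot)$, $e(\cdot)$, so it belongs to $N$.

Conversely, let $g\in G_n(F)$ be equal to $\Psi(1)$, where $\Psi\in G_r(F[z])$ and $\Psi(0)=1$. Apply Lemma \ref{lift} to $(\xi,\eta)=\Psi P_n$. Adding a multiple of $p(\xi)$ to $h$, we can assume that $h(0)=h(1)=1$. Since $(\xi,\eta)=(n,0)$ at $z=0,1$, we have $\Phi(0)=\Phi(1)=1$. The path $\Psi^{-1}\Phi'\in G_n(F[z])$ therefore takes the values $W(0)$ and $g^{-1}W(1)$. By (\ref{word}), the class of $g$ lies in $M$.

The identity $\rho(b)k_w(a)\rho(b)^{-1}=k_w(b)^{-1}k_w(ab)$ shows that any element of $M$ is a product of elements $k_w(a)^{\pm1}$ and one element $\rho(b)$. If its Jacobian is 1, then $b=1$. \hfill $\Box$

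\begin{corollary}
\label{base}
The group $SM_2$ is trivial.
\end{corollary}

\noindent
{\it Proof.} The group $SM_1$ is trivial by (\ref{alex}) with the origin at $P_1$, since $SL_2(F)$ is generated by elementary matrices. For $n=2$ the maps $k_w(a)$ are affine, fix $P_1$ and $P_2$, and have Jacobian 1. So they are of the form $e(\mu)\in G_2^0$. \hfill $\Box$

\begin{lemma}
\label{recip}
Let $h\equiv1\pmod p$, and let $W$ be given by Lemma \ref{lift} with $\xi=z$, $\eta=1$. Then the class of $R_b(h(b))^{-1}W(b)$ in $M$ is the same for all $b\in V$ with $h(b)\neq0$.
\end{lemma}

\noindent
{\it Proof.} The path $\Phi_0=e(z-n)v(1/p(n))$ also takes $P_n$ to $(z,1)$, hence $\gamma=\Phi_0^{-1}\Phi'\in G_n(F[z])$. We have
$$\Phi_0(b)=v(1/p(b))\,g_b,\qquad \Phi(b)=v(h(b)/p(b))\,g_b.$$
Since $\rho(a)^{-1}v(\mu)=v(\mu/a)\rho(a)^{-1}$, we get $\gamma(b)=R_b(h(b))^{-1}W(b)$. \hfill $\Box$

\section{The invariant $Z$}
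\label{inv}

\subsection{Cohomology of complements of arrangements}

Let $\K_m$ be the Zariski sheaf of Milnor $K$-groups of degree $m$, tensored with $\Q$. We use the following facts about smooth varieties over a field of characteristic zero, see \cite{Ke}, \cite{Ro}. The groups $H^q(X,\K_m)$ do not change when $X$ is multiplied by $\A^1$. For a smooth closed subvariety $X''\subset X'$ of codimension $d$ there is a long exact sequence
\begin{equation}
\label{loc}
\cdots\to H^q(X',\K_m)\to H^q(X'\setminus X'',\K_m)\to H^{q-d+1}(X'',\K_{m-d})\to\cdots
\end{equation}
Its last displayed map, the {\em residue}, is linear up to sign over $H^*(X',\K_*)$. Finally, $K_m(\Q)\otimes\Q=0$ for $m\geq2$, see \cite{BT}.

Let $H_1,\dots,H_k$ be distinct hyperplanes in an affine space $E$ over $\Q$. We call $E\setminus\bigcup H_i$ a {\em simple complement}, and $(E\times E)\setminus\bigcup(H_i\times H_i)$ a {\em double complement}. The varieties $C_n$ and $\A^2\setminus0$, which we consider over $\Q$, are double complements.

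\begin{lemma}
\label{van}
If $X$ is a simple complement, then $H^q(X,\K_m)=0$ whenever $q\geq1$ or $m\geq\dim X+2$. If $X$ is a double complement, then $H^q(X,\K_m)=0$ for $m\geq2q+2$.
\end{lemma}

\noindent
{\it Proof.} Both statements hold for affine spaces. In general $X=X'\setminus X''$, where $X'$ is defined by $H_1,\dots,H_{k-1}$, and $X''$ by their traces on $H_k$. Use (\ref{loc}) with $d=1$ or $d=2$, and induction on $k$. \hfill $\Box$
\medskip

Let $\omega\in H^1(\A^2\setminus0,\K_2)$ be the class of the torsor with transition function $\{x,y\}$ between the charts $x\neq0$ and $y\neq0$. Its residue at the origin is $\pm1$. By (\ref{loc}), the cohomology of $X\times(\A^2\setminus0)$ is a free module with basis $1,\omega$ over that of $X$. Homotheties change $\{x,y\}$ by a coboundary, so they preserve $\omega$.

Let $\omega_{ij}=\omega_{ji}\in H^1(C_n,\K_2)$ be induced from $\omega$ by the difference of the $i$-th and $j$-th points. These classes anticommute, and they satisfy Arnold's relation:

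\begin{lemma}
\label{arn}
$\omega_{12}\omega_{23}+\omega_{23}\omega_{31}+\omega_{31}\omega_{12}=0$ in $H^2(C_3,\K_4)$.
\end{lemma}

\noindent
{\it Proof.} Denote this sum by $\alpha$. Let $X'\simeq\A^2\times(\A^2\setminus0)^2$ be the space in which the first two points may coincide, and $X''\subset X'$ be the set where they do. The residue of $\alpha$ along $X''$ is $\pm(\omega_{23}-\omega_{31})|_{X''}=0$. So $\alpha$ comes from $X'$, that is, $\alpha=\nu\,\omega_{23}\omega_{31}$ with $\nu\in\Q$. By cyclic symmetry also $\alpha=\nu\,\omega_{12}\omega_{23}$. The residue of the last class is $\pm\nu\,\omega_{23}$, hence $\nu=0$. \hfill $\Box$

\subsection{The torsor and its monodromy}

Let $\fh=\bigoplus_{m\geq1}\fh^m$ be a graded Lie algebra over $\Q$ with finite-dimensional components. The truncated Campbell--Hausdorff formula makes $\U_m=\bigoplus_{j\leq m}\fh^j\otimes\K_{2j}$ a sheaf of groups. It is a central extension of $\U_{m-1}$ by $\fh^m\otimes\K_{2m}$.

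\begin{definition} \rm
An $\fh$-{\em torsor} on $X$ is a sequence of right $\U_m$-torsors $\T_m$ with equivariant maps $\T_m\to\T_{m-1}$. Its {\em sections} are compatible sequences of sections. Its {\em linear part} is the class of $\T_1$ in $\fh^1\otimes H^1(X,\K_2)$.
\end{definition}

\begin{proposition}
\label{tors}
On a simple complement every $\fh$-torsor has a section. On a double complement two $\fh$-torsors with the same linear part are isomorphic. On $C_n$ there is a $\ft_n$-torsor $\T$ with linear part $\sum_{i<j}t_{ij}\otimes\omega_{ij}$.
\end{proposition}

\noindent
{\it Proof.} The obstruction to lifting a section or an isomorphism from level $m-1$ to level $m$ lies in $\fh^m\otimes H^1(X,\K_{2m})$. The obstruction to lifting a torsor lies in $\fh^m\otimes H^2(X,\K_{2m})$. By Lemma \ref{van}, only the lifting of $\T_1$ to $\T_2$ on $C_n$ needs an argument. If $\varphi_{ab}$ is a \v Cech cocycle of $\T_1$, this obstruction is the class of $\frac12[\varphi_{ab},\varphi_{bc}]$. By the relations of $\ft_n$ it is equal to
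$$\sum_{i<j<k}[t_{ij},t_{jk}]\otimes(\omega_{ij}\omega_{jk}+\omega_{jk}\omega_{ki}+\omega_{ki}\omega_{ij}),$$
which is zero by Lemma \ref{arn}. \hfill $\Box$
\medskip

For any torsor on $S\times\A^d$, where $S$ is smooth, each section over $S\times0$ extends uniquely to $S\times\A^d$. This follows by induction on $m$ from the homotopy invariance of $H^0$ and $H^1$. So a polynomial map $\beta:F\to C_n$ defines a {\em transport} from the fiber of $\T$ over $\beta(0)$ to the fiber over $\beta(1)$. It commutes with the right action of the group $\widehat\G_n=\prod_m\ft_n^m\otimes K_{2m}(F)$. Moreover,
\begin{itemize}
\item[$(*)$] for any polynomial map $F^d\to C_n$, the transport along a broken line in $F^d$ depends only on its ends.
\end{itemize}

The fiber of $\T$ over $P$ has exactly one element $\tau$ defined over $\Q$, because $K_{2m}(\Q)\otimes\Q=0$.

\begin{definition} \rm
For a braid $\beta$, $Z(\beta)\in\widehat\G_n$ is the element such that the transport along $\beta$ takes $\tau$ to $\tau Z(\beta)$.
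\end{definition}

By $(*)$, $Z$ is an isotopy invariant. We shall see in \S\ref{final} that its values lie in $\G_n$.

Let $\B$ be the group of paths $\Phi$ with $\Phi(0)=1$ and $\Phi(1)P=P$. By Theorem \ref{straight} any braid has the form $\Phi P$ for some path $\Phi$. Replacing $\Phi$ by $\Phi\,\Phi(0)^{-1}$, we can take $\Phi\in\B$.

Let $\Omega\subset\B$ be the subgroup defined by $\Phi(1)=1$. An automorphism of $F^3$ preserving the planes $z=0$ and $z=1$ preserves the function $z$. So $\Omega$ is exactly the group which defines the equivalence of braids.

Formulas (\ref{std}) make sense with any point $P_j$ in the role of $P_n$: replace $n$ by $j$ and $p$ by $\prod_{i\neq j}(x-i)$, and let $w$ be any non-root of this polynomial. Multiplying by $z$ the parameters of the six shears that form $k_w(a)$, we get a path $\Phi_{j,w,a}\in\B$.

\begin{proposition}
\label{props}
{\rm a)} $Z(\Phi\Psi P)=Z(\Phi P)Z(\Psi P)$ for $\Phi,\Psi\in\B$.

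{\rm b)} Deleting the last strand corresponds under $Z$ to the homomorphism $\ft_n\to\ft_{n-1}$ which kills all $t_{in}$.

{\rm c)} If $\Theta\in\Omega$, then $Z(\Theta P)\in\theta\otimes K_2(F)$. If this element is zero, then $\Theta$ is joined to the identity by a polynomial family in $\Omega$.

{\rm d)} With a suitable choice of the sign of $\omega$,
\begin{equation}
\label{rect}
Z(\Phi_{j,w,a}P)=\sum_{i\neq j}t_{ij}\otimes\left\{\frac{w-i}{j-i},\,a\right\}.
\end{equation}
\end{proposition}

\noindent
{\it Proof.} a) Apply $(*)$ to the map $(s,z)\mapsto\Phi(s)\Psi(z)P$, comparing the diagonal with the broken line $(0,0)$, $(0,1)$, $(1,1)$.

b) The image of $\T$ under this homomorphism and the torsor induced from $C_{n-1}$ have the same linear part. So they are isomorphic over $\Q$.

c) By (\ref{alex}), $\Theta$ is joined in $\Omega$ to a matrix $L\in SL_2(F[z])$. The braid $LP$ is the image of the first column of $L$ under the map $\A^2\setminus0\to C_n$, $u\mapsto(u,2u,\dots,nu)$. The torsor induced from $\T$ by this map has linear part $\theta\otimes\omega$. By Proposition \ref{tors} it is the image of the torsor $\omega$ under $\kappa\mapsto\theta\otimes\kappa$. Thus $Z(\Theta P)=\theta\otimes\kappa(L)$, where $\kappa(L)$ is the monodromy of $\omega$ along the first column.

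Now we use the known case of two strands. By \cite{Mo}, Theorem 7.13, $\pi_1^{\A^1}(SL_2)=\pi_1^{\A^1}(\A^2\setminus0)$ is the Milnor--Witt sheaf ${\bf K}_2^{MW}$, the universal covering having the symbol of $(x,y)$ as its transition function. For our field $K_2^{MW}(F)=K_2(F)$, so $\kappa(L)$ is the class of $L$ in $\pi_1^{\A^1}(SL_2)(F)$. By \cite{AHW} this group is the group of polynomial loops in $SL_2$ modulo polynomial homotopies with fixed ends. This gives the second assertion.

d) These braids form a family over $\Q$ whose parameter $(w,a)$ runs over a two-dimensional simple complement $S$. So $Z_m$ is the value of an element of $\ft_n^m\otimes H^0(S,\K_{2m})$, and vanishes for $m\geq2$ by Lemma \ref{van}.

By $(*)$ we can perform the six shears one after another. Then only $P_j$ moves, along the broken line
$$(j,0),\ (j,a),\ (w,a),\ (w,0),\ (w,1),\ (j,1),\ (j,0).$$
The torsor $\omega_{ij}$ has sections over the sets $x\neq i$ and $y\neq0$, which differ by $\{x-i,y\}$. The vertical segments lie in the first set, and the horizontal ones in the second. The four changes of section contribute $\{w-i,a\}-\{j-i,a\}$. \hfill $\Box$
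\medskip

By (\ref{alex}), any $g\in G_n(F)$ with Jacobian 1 is equal to $\Phi(1)$ for some $\Phi\in\B$. By a) and c), the rule $g\mapsto Z(\Phi P)$ defines a homomorphism
$$\bar Z:SM_n\to\widehat\G_n/(\theta\otimes K_2(F)).$$

\subsection{Proof of Theorem \ref{ftype}}

Fix a diagram, and choose the polynomials $y_i$ so that they depend affinely on $\lambda\in\Lambda={\mathbb G}_m^\delta$. We get a map $\Lambda\times\A^1\to C_n$.

Let $Y_0\subset C_n$ be the set where all abscissas are distinct. Let $Y_{ij}$ be the set where $y_i\neq y_j$ and $x_k\neq x_l$ for all pairs $\{k,l\}\neq\{i,j\}$. These are simple complements, so $\T$ has sections $\sigma_0$, $\sigma_{ij}$ over them, and $\sigma_0(P)=\tau$. By (\ref{loc}), the transition function on $Y_0\cap Y_{ij}$ has the form $\alpha+\alpha'\cdot\{y_i-y_j\}$, where $\alpha,\alpha'$ depend only on the abscissas.

Let $O\subset\A^1$ be the complement of all crossings. Our map takes $\Lambda\times O$ to $Y_0$, and $\Lambda\times(O\cup\{c\})$ to some $Y_{ij}$. Consider the sheaf $\mathcal H$ on $\A^1$ whose component of degree $m$ consists of sums of terms
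$$\alpha\cdot\{\lambda_{c_1},\dots,\lambda_{c_k}\},\qquad k\leq m,\quad \alpha\in\ft_n^m\otimes\K_{2m-k}.$$
It is closed under the bracket, hence is a sheaf of groups, and it contains the induced transition functions. Its components are direct sums of sheaves $\K_j$, which have no $H^1$ on $\A^1$.

So the induced torsor has a global section equal to $\sigma_0f$ over $\Lambda\times O$, with $f\in\mathcal H(O)$. Then $Z=f(1)f(0)^{-1}$, and $Z_m$ is a sum of terms of the above form with constant $\alpha$. The $(m+1)$-st differences of such terms vanish. The second assertion of the theorem follows from Theorem \ref{main}. \hfill $\Box$

\section{Main technical result}
\label{inj}

\begin{theorem}
\label{tech}
For $n\geq3$ the homomorphism $\bar Z$ is injective on $N$.
\end{theorem}

The proof takes the rest of \S\ref{inj}. We first describe the Abelian consequences of the reciprocity law. Then we replace $M$ by a Lie algebra, in which this law becomes linear.

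\subsection{From reciprocity to symbols}

Let $\mathcal F$ be the multiplicative group of rational functions of $z$ without zeros or poles at $1,\dots,r$. For $f\in\mathcal F$ put $\bar f=(f(1),\dots,f(r))\in(F^*)^r$, and let $\lt f\in F^*z^{\Z}$ be its leading term at infinity. By interpolation, any pair $(\bar f,\lt f)$ is realized by a function whose zeros and poles avoid a given finite subset of $V$.

Put $\varepsilon_i(w)=(w-i)/(n-i)$. A function with $\lt f=1$ is a product of factors $((z-w)/(z-n))^{\pm1}$. Therefore
\begin{equation}
\label{span}
\mbox{the vectors }(\varepsilon_1(w),\dots,\varepsilon_r(w)),\ w\in V,\mbox{ generate }(F^*)^r.
\end{equation}

\begin{definition} \rm
A family of homomorphisms $\ell_w:F^*\to E$, $w\in V$, to an Abelian group is {\em reciprocal} if for any polynomial $h\equiv1\pmod p$ the element
$$\ell_b(h(b))-\sum_c\ord_c(h)\,\ell_c(b-c)$$
is the same for all $b\in V$ with $h(b)\neq0$. Here $c$ runs over the roots of $h$.
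\end{definition}

\begin{lemma}
\label{symb}
For a reciprocal family there are homomorphisms $\chi_i:K_2(F)\to E$, $i=1,\dots,r$, such that
$$\ell_w(a)-\ell_n(a)=\sum_i\chi_i\{\varepsilon_i(w),a\}.$$
\end{lemma}

\noindent
{\it Proof.} Call $f,g\in\mathcal F$ {\em disjoint} if their divisors have no common points in $V$. For such functions put
$$\langle f,g\rangle=\sum_{c\in V}\ord_c(f)\,\ell_c(g(c))-\sum_{c\in V}\ord_c(g)\,\ell_c(f(c)).$$
This expression is biadditive and antisymmetric.

1. We have $\langle f,h\rangle=0$ if $\lt f=1$ and $\bar h=1$. Indeed, $f$ is a product of factors $(z-b)/(z-b')$ with $b,b'$ in its divisor, and $h$ is a ratio of two polynomials congruent to $1$ modulo $p$ and disjoint from $f$. For such a factor and such a polynomial the equality is the reciprocity condition.

2. Suppose that $\lt f=1$ and $\bar f=1$. Any $g$ disjoint from $f$ is a product $g_1g_2$ of functions disjoint from $f$ with $\bar g_1=1$ and $\lt g_2=1$. By step 1, $\langle f,g\rangle=0$. Hence in general $\langle f,g\rangle$ depends only on $\bar f,\lt f,\bar g,\lt g$. (To compare two pairs, first move $f$ off both second arguments.) Using step 1 again, we get
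$$\langle f,g\rangle=B(\bar f,\bar g)+B_\infty(\lt f,\lt g)$$
with biadditive antisymmetric $B$ and $B_\infty$. Since $F^*$ is divisible, $B$ vanishes if one of its arguments has finite order.

3. Let $\alpha\in(F\setminus\{0,1\})^r$. Put $h=1+2zp(z)$, and choose a monic polynomial $f$ of degree $r+1$, coprime to $h$, with $\bar f=\alpha$. Then $g=h-f$ is also monic of degree $r+1$, and $\bar g=1-\alpha$. Directly from the definition,
$$\langle f,g\rangle-\langle f,h\rangle-\langle h,g\rangle=\sum_c\ord_c(h)\,\ell_c(-1).$$
By step 2, all terms here except $B(\alpha,1-\alpha)$ are independent of $\alpha$. Taking $\alpha=(-1,\dots,-1)$, we conclude that $B(\alpha,1-\alpha)=0$ for all $\alpha$.

4. Write $B(\alpha,\alpha')=\sum_{i,j}B_{ij}(\alpha_i,\alpha'_j)$. Let $\zeta$ be a primitive sixth root of unity, so that $1-\zeta$ is also a root of unity. Setting all coordinates of $\alpha$ but one equal to $\zeta$, we get $B_{ii}(a,1-a)=0$. So $B_{ii}$ defines a homomorphism $\chi_i$ on $K_2(F)$.

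Leaving two coordinates $i\neq j$ free, we get $B_{ij}(a,1-b)=B_{ij}(1-a,b)$. Comparison with the same equality for $1/b$ gives $B_{ij}(a,b)=2B_{ij}(1-a,b)$. Applying this twice, we get $3B_{ij}=0$, and $B_{ij}=0$ by divisibility.

Finally, take $f=(z-w)/(z-n)$ and $g=a$. \hfill $\Box$

\subsection{The Lie algebra of the group $M$}

For $a\in F^*$ let $M(a)$ be the normal closure in $M$ of all $R_w(a)$, $w\in V$. Fix a complement $U\subset F^*$ to the subgroup of roots of unity. It is a vector space over $\Q$.

\begin{lemma}
\label{nilp}
{\rm a)} If $\zeta$ is a root of unity, then $R_w(\zeta)$ is central in $M$.

{\rm b)} $M(b)$ commutes with $M(1-b^m)$ whenever $m\geq1$ and $b^m\neq1$.

{\rm c)} If $a$ runs over a finite-dimensional subspace of $U$, then the groups $M(a)$ generate a nilpotent group.
\end{lemma}

\noindent
{\it Proof.} Let $C(a)$ be the set of $b$ such that $M(b)$ commutes with $M(a)$. It is a subgroup of $F^*$, and $b\in C(a)$ is equivalent to $a\in C(b)$. Also $C(1/a)=C(a)$.

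By Lemma \ref{stein}, for $a\neq1$ the group $C(a)$ contains $1-a$ and $1-1/a$, hence $-a$ and $a^2$. So $a$ and $a^2$ lie in $C(a^2)$. Every element of $F^*$ is a square, therefore all groups $M(a)$ are Abelian.

By Fitting's theorem, a product of $k$ Abelian normal subgroups is nilpotent of class $\leq k$. In particular, the commutator is bimultiplicative in $M(\zeta)M(b)$. If $\zeta^m=1$, it follows that $R_w(\zeta)$ commutes with $R_{w'}(b^m)$ for all $b$ and $w'$. This proves a).

Now $C(\zeta b)=C(b)$, and b) follows from $1-b^m=\prod_{\zeta^m=1}(1-\zeta b)$.

When $a$ runs over a line in $U$, the groups $M(a)$ form a directed family. So their union is an Abelian normal subgroup, and c) follows from Fitting's theorem. \hfill $\Box$
\medskip

We do not know yet that $N$ is torsion-free, so we work with a covering group.

\begin{lemma}
\label{lie}
There are a locally nilpotent Lie algebra $\fm$ over $\Q$, generated by the images of linear maps $\ell_w:U\to\fm$, and a group homomorphism $\pi:\fm\to M$ such that

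{\rm a)} the kernel of $\pi$ lies in the center $\fz$ of $\fm$;

{\rm b)} if $\pi(\eta)$ commutes with $\pi(s\xi)$ for all $s\in\Q$, then $[\xi,\eta]=0$;

{\rm c)} $\pi(\ell_w(a))=R_w(a)$ and $[\ell_w(a),\ell_w(b)]=0$ for $a,b\in U$.
\end{lemma}

\noindent
{\it Proof.} Choose a basis of $U$. Let $I$ be a finite set of pairs $(w,a)$, where $w\in V$ and $a$ is a basis element. The maps $s\mapsto R_w(a^s)$ define a homomorphism to $M$ from the free product $\Gamma$ of $|I|$ copies of $\Q$. By Lemma \ref{nilp} it factors through the largest quotient $\Gamma_k$ of $\Gamma$ of some nilpotency class $k$.

Let $\ff_{I,k}$ be the free nilpotent Lie algebra of class $k$ over $\Q$ on the set $I$. The graded Lie ring of the lower central series of $\Gamma_k$ is generated by $\Q^I$, so it is a quotient of $\ff_{I,k}$. Hence the natural homomorphism $\Gamma_k\to\ff_{I,k}$ is bijective on the graded Lie rings, and is an isomorphism. We obtain a homomorphism $\ff_{I,k}\to M$.

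The lines contained in its kernel generate a normal subgroup which is a subalgebra, that is, an ideal. Let $\fm_I$ be the quotient by this ideal. It does not depend on $k$, and $\fm_I\subset\fm_{I'}$ for $I\subset I'$. Let $\fm$ be the union of all $\fm_I$, with the induced map $\pi$. By construction $\ker\pi$ contains no lines.

A non-central normal subgroup of the nilpotent group $\fm_I$ contains a non-central element $\eta$ of the second center. It then contains all commutators $s[\xi,\eta]$ of $s\xi$ with $\eta$, and hence a line. This proves a).

In the situation of b), the group commutators of $s\xi$ and $\eta$ lie in $\ker\pi\subset\fz$. So they are equal to $s[\xi,\eta]$, and $[\xi,\eta]=0$ since $\ker\pi$ contains no lines.

In particular, generators with the same $w$ commute. Extending them to linear maps $\ell_w$, we get c). \hfill $\Box$
\medskip

Extend $\ell_w$ to $F^*$ by zero on roots of unity. By Lemma \ref{nilp} a), $\pi(\ell_w(a))$ differs from $R_w(a)$ by a central element of $M$. Let $\fm(a)$ be the ideal generated by all $\ell_w(a)$, $w\in V$.

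\begin{lemma}
\label{rel}
{\rm a)} $[\fm(a),\fm(1-a)]=0$ for $a\neq0,1$.

{\rm b)} The family $\ell_w:F^*\to\fm/\fz$ is reciprocal.
\end{lemma}

\noindent
{\it Proof.} a) The ideal $\fm(a)$ is spanned by the conjugates $\xi$ of the elements $\ell_w(a)$, and $\fm(1-a)$ by the analogous elements $\eta$. Up to central factors, $\pi(\eta)\in M(1-a)$ and $\pi(\xi/m)\in M(b)$, where $b^m=a$. Apply Lemmas \ref{nilp} b) and \ref{lie} b).

b) Fix $h=h_0\prod(z-c_j)^{d_j}\equiv1\pmod p$ and two points $b,b'\in V$ where $h\neq0$. Apply Lemma \ref{recip} to all powers $h^m$, $m\geq1$. In (\ref{word}) and (\ref{rec}) this only multiplies the exponents $d_j$ by $m$. So we obtain relations
$${\bf w}\bigl(R_{w_1}(a_1)^m,\dots,R_{w_k}(a_k)^m\bigr)=1,$$
where the group word $\bf w$ and the pairs $(w_i,a_i)$ do not depend on $m$.

For infinitely many $m$ all $a_i^m$ lie in $U$. For these $m$ the element
$${\bf w}\bigl(m\ell_{w_1}(a_1),\dots,m\ell_{w_k}(a_k)\bigr)\in\fm$$
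lies in $\ker\pi\subset\fz$. By the Campbell--Hausdorff formula it is a polynomial in $m$, so all its coefficients lie in $\fz$. Conjugations do not affect the linear coefficient. It is therefore the difference of the values at $b$ and $b'$ of the expression
$$-\ell_b(h(b))+\sum_jd_j\,\ell_{c_j}(b-c_j),$$
as required. \hfill $\Box$

\subsection{Proof of Theorem \ref{tech}}

Let $g\in N$ and $\bar Z(g)=0$.

1. {\em The element $g$ lies in $\pi([\fm,\fm])$.} By Lemma \ref{gen}, $g=\prod_sk_{w_s}(a_s)^{\nu_s}$. Since $n\geq3$, the elements $t_{1n},\dots,t_{rn},\theta$ are linearly independent. So (\ref{rect}) gives
$$\sum_s\nu_s\{\varepsilon_i(w_s),a_s\}=0\qquad\mbox{for all } i.$$
By Lemma \ref{recip}, the family $R_w:F^*\to M/[M,M]$ is reciprocal. Lemma \ref{symb} now shows that $g\in[M,M]$. The group $M$ is generated by $\pi(\fm)$ and central elements, hence $[M,M]\subset\pi([\fm,\fm])$.

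2. {\em Elimination of $\rho$.} Put $D=\ell_n$ and $\kappa_w=\ell_w-D$. Let $\fn$ be the subalgebra generated by all $\kappa_w(a)$. By Lemma \ref{rel} a), the bracket $[\ell_w(a),\ell_{w'}(b)]$ is an additive function of $\{a,b\}\in K_2(F)$. So it is antisymmetric in $a,b$ and vanishes for $a=b$.

It follows that $\pi(\kappa_w(a))=k_w(a)$ for $a\in U$, whence $\pi(\fn)\subset N$. It also follows that $[\kappa_w(a),D(b)]=[D(a),\kappa_w(b)]$. Expanding the equality $[\ell_w(a),\ell_w(b)]=0$, we find
$$[D(a),\kappa_w(b)]=-\tfrac12\,[\kappa_w(a),\kappa_w(b)].$$
Therefore $[\fm,\fm]=[\fn,\fn]$.

3. {\em An upper bound for $[\fn,\fn]$.} Lemmas \ref{rel} b) and \ref{symb} give homomorphisms $\chi_i:K_2(F)\to\fm/\fz$ with $\kappa_w(a)\equiv\sum_i\chi_i\{\varepsilon_i(w),a\}$. Given $i$ and $b$, choose by (\ref{span}) integers $\nu_w$ such that $\prod_w\varepsilon_l(w)^{\nu_w}$ is equal to $b$ for $l=i$ and to $1$ for $l\neq i$. Then $\chi_i\{b,a\}$ is represented by
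\begin{equation}
\label{repr}
\sum_w\nu_w\kappa_w(a)\in\fn\cap\fm(a).
\end{equation}
By the antisymmetry of symbols it also has a representative in $\fm(b)$.

Let $\ff=\bigoplus\ff^m$ be the free Lie algebra on the letters $t_{1n},\dots,t_{rn}$. Take a bracket monomial of length $m\geq2$, and replace its $s$-th letter $t_{in}$ by $\chi_i\{a_{2s-1},a_{2s}\}$, for all $s$. The result is a well-defined element of $[\fn,\fn]$, because brackets do not see $\fz$.

This element is additive in each of $a_1,\dots,a_{2m}$. It vanishes if two neighboring arguments are $a$ and $1-a$. This is clear if they belong to one symbol. Otherwise, the smallest subbracket containing both symbols lies in $[\fm(a),\fm(1-a)]=0$. So the element is an additive function of $\{a_1,\dots,a_{2m}\}\in K_{2m}(F)$.

Symbols of even degree commute, hence this substitution respects antisymmetry and the Jacobi identity. We obtain a surjective linear map
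$$\sigma:\bigoplus_{m\geq2}\ff^m\otimes K_{2m}(F)\to[\fn,\fn].$$

4. {\em Comparison with $\bar Z$.} The map $\bar Z\circ\pi$ is a group homomorphism on $\fn$, hence a Lie homomorphism. By (\ref{rect}) it takes $\kappa_w(a)$ to $\sum_it_{in}\otimes\{\varepsilon_i(w),a\}$, and so takes the element (\ref{repr}) to $t_{in}\otimes\{b,a\}$. Thus $\bar Z\circ\pi\circ\sigma$ is induced by the natural map $\ff\to\ft_n$. This map is injective: $t_{1n},\dots,t_{rn}$ freely generate the kernel of $\ft_n\to\ft_{n-1}$, see \cite{Ko1}, \cite{CG}.

By steps 1--3, $g=\pi(\sigma(\xi))$ for some $\xi$. Since $\bar Z(g)=0$, we have $\xi=0$ and $g=1$. \hfill $\Box$

\section{Proofs of Theorems \ref{main} and \ref{mcg}}
\label{final}

\subsection{Injectivity of $\bar Z$}
For $n=2$ this is Corollary \ref{base}. Let $n\geq3$ and $\bar Z(g)=0$. By Proposition \ref{props} b) and induction, the image of $g$ in $SM_{n-1}$ is trivial. So $g\in N$, and $g=1$ by Theorem \ref{tech}.

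\subsection{The image of $Z$}
By Proposition \ref{props} a), this image is a subgroup of $\widehat\G_n$. It contains the lines spanned by the elements (\ref{rect}). By (\ref{span}), which holds equally for each strand $j$, these lines span $\ft_n^1\otimes K_2(F)$. This space generates the Lie algebra $\G_n$. Hence the image contains $\G_n$.

We prove the opposite inclusion by induction, starting from $\widehat\G_2=\G_2$. Let $\Phi\in\B$. The value of $Z$ on the first $n-1$ strands of $\Phi P$ lies in $\G_{n-1}$, and the map $\G_n\to\G_{n-1}$ is onto. So we can make this value zero by multiplying $\Phi$ by some $\Psi\in\B$ with $Z(\Psi P)\in\G_n$. Then the class of $\Phi(1)$ lies in $N$, by the injectivity of $\bar Z$ for $n-1$ strands. Lemma \ref{gen} and (\ref{rect}) give $Z(\Phi P)\in\G_n$.

Thus the image of $Z$ is $\G_n$, and Theorem \ref{mcg} is proved. \hfill $\Box$

\subsection{End of the proof of Theorem \ref{main}}
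Let $\beta=\Phi P$ and $\beta'=\Phi'P$, where $\Phi,\Phi'\in\B$. If $\beta'=\Theta\beta$ with $\Theta\in\Omega$, then
\begin{equation}
\label{last}
Z(\beta')=Z(\Theta P)+Z(\beta),\qquad Z(\Theta P)\in\theta\otimes K_2(F),
\end{equation}
by Proposition \ref{props} a), c).

Conversely, let $Z(\beta')-Z(\beta)\in\theta\otimes K_2(F)$. Since $\bar Z$ is injective, $\Phi(1)=\Phi'(1)\gamma(1)$ for some $\gamma\in G_n(F[z])$ with $\gamma(0)=1$. Then $\Theta=\Phi'\gamma\Phi^{-1}$ lies in $\Omega$ and takes $\beta$ to $\beta'$. This proves statement (2).

If $Z(\beta)=Z(\beta')$, then $Z(\Theta P)=0$ by (\ref{last}), and the braids are ambient isotopic by Proposition \ref{props} c). Ambient isotopic braids are isotopic, and $Z$ is an isotopy invariant. This proves statement (1). \hfill $\Box$

\section{Two problems}
\label{problems}

1. Invariants of finite order can be defined in the same way for the complex knots in $\C^3$ of \cite{V}, using nodal plane projections. Do they separate these knots up to polynomial automorphisms? Our argument does not apply directly: the strands of a knot are permuted by the monodromy of the height function, so they cannot be straightened one at a time.

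2. Find the group of isotopy classes of polynomial braids over a field which is not algebraically closed. Over $\R$, restriction to $0\leq z\leq1$ maps these classes to Artin's pure braid group.

\begin{thebibliography}{99}

\bibitem{A} V.I.~Arnold et al., {\it Arnold's problems}, Springer and Phasis, 2004.

\bibitem{Ar} E.~Artin, {\it Theory of braids}, Ann. of Math. 48 (1947), 101--126.

\bibitem{AHW} A.~Asok, M.~Hoyois, M.~Wendt, {\it Affine representability results in $\A^1$-homotopy theory II: principal bundles and homogeneous spaces}, Geom. Topol. 22 (2018), 1181--1225.

\bibitem{AM} A.~Asok, F.~Morel, {\it Smooth varieties up to $\A^1$-homotopy and algebraic $h$-cobordisms}, Adv. Math. 227 (2011), 1990--2058.

\bibitem{BN} D.~Bar-Natan, {\it Vassiliev homotopy string link invariants}, J. Knot Theory Ramifications 4 (1995), 13--32.

\bibitem{BT} H.~Bass, J.~Tate, {\it The Milnor ring of a global field}, in: Algebraic $K$-theory II, Lect. Notes Math. 342, Springer, 1973, 349--446.

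\bibitem{CG} F.R.~Cohen, S.~Gitler, {\it On loop spaces of configuration spaces}, Trans. Amer. Math. Soc. 354 (2002), 1705--1748.

\bibitem{FD} A.S.~Frolov, I.S.~Dorofeev, {\it On the motivic approach to the Abhyankar rectifiability problem and concrete rectifications}, arXiv:2610.38474.

\bibitem{Ga} H.~Garland, {\it A finiteness theorem for $K_2$ of a number field}, Ann. of Math. 94 (1971), 534--548.

\bibitem{HK} P.~Hu, I.~Kriz, {\it The Steinberg relation in $\A^1$-stable homotopy}, Int. Math. Res. Notices 2001, 907--912.

\bibitem{KZ} S.~Kaliman, M.~Zaidenberg, {\it Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups 4 (1999), 53--95.

\bibitem{Ke} M.~Kerz, {\it The Gersten conjecture for Milnor $K$-theory}, Invent. Math. 175 (2009), 1--33.

\bibitem{KhR} B.~Khesin, A.~Rosly, {\it Polar homology and holomorphic bundles}, Philos. Trans. Roy. Soc. London Ser. A 359 (2001), 1413--1427.

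\bibitem{Kh} E.I.~Khukhro, {\it $p$-Automorphisms of finite $p$-groups}, Cambridge Univ. Press, 1998, Chapters 9, 10.

\bibitem{Ko1} T.~Kohno, {\it S\'erie de Poincar\'e--Koszul associ\'ee aux groupes de tresses pures}, Invent. Math. 82 (1985), 57--75.

\bibitem{Ko2} T.~Kohno, {\it Vassiliev invariants and de Rham complex on the space of knots}, Contemp. Math. 179 (1994), 123--138.

\bibitem{LR} C.~Lemari\'e-Rieusset, {\it The quadratic linking degree}, arXiv:2210.11048.

\bibitem{Mo} F.~Morel, {\it $\A^1$-algebraic topology over a field}, Lect. Notes Math. 2052, Springer, 2012.

\bibitem{Ro} M.~Rost, {\it Chow groups with coefficients}, Doc. Math. 1 (1996), 319--393.

\bibitem{V} V.A.~Vassiliev, {\it Cohomology of spaces of complex knots}, arXiv:2207.08247.

\bibitem{VW} K.~Voelkel, M.~Wendt, {\it On $\A^1$-fundamental groups of isotropic reductive groups}, arXiv:1207.2364.

\bibitem{WW} M.~Wendt, T.~Wittich, {\it Algebraic knots and their universal $K_2^{MW}$-coverings}, arXiv:2607.17716.

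\end{thebibliography}
\end{document}
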